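\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\am}[1]{[\![#1]\!]}

\begin{document}
\title{Maximum modulus and decay estimates of the Stokes semigroup
outside an arbitrary convex obstacle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider a viscous incompressible fluid filling the complement of a closed
convex set $K\subset\R^n$, $n\geq3$. The obstacle may be unbounded, may have
edges and vertices, and may have no interior. We prove the maximum modulus
theorem for the Stokes semigroup, its $L^q$-$L^r$ estimates for
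$1\leq q\leq r\leq\infty$ with $r\geq2$, and gradient estimates for
$1\leq q\leq r\leq2$. They hold for all times with a constant depending on
the dimension alone. In 3D we prove
$\|u\|_\infty^2\leq C\|\nabla u\|_2\|Au\|_2$ for the Stokes operator $A$ with
an absolute constant. This answers, for convex obstacles, the question of
Heywood and Xie whether such an inequality holds independently of the domain.
As an application, Leray's existence time for bounded data and Kato's
smallness condition in $L^n$ for the Navier-Stokes system can be chosen
independently of the obstacle.
\end{abstract}

\section{Introduction}

We study the solution operator $e^{-tA}:f\mapsto u(\cdot,t)$ of the Stokes
system
\begin{equation}
\begin{split}
\partial_tu&=\Delta u-\nabla p,\\
\dv u&=0,\\
u|_{\partial D}&=0,\\
u(\cdot,0)&=f,
\end{split}
\label{IVP}
\end{equation}
in $D\times(0,\infty)$, where $D=\R^n\setminus K$, $n\geq3$, and the obstacle
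$K$ is closed and convex. Balls, polytopes, infinite cylinders, wedges and
flat plates are examples. Our concern is the estimate
\begin{equation}
\|e^{-tA}f\|_r\leq Ct^{-(n/q-n/r)/2}\|f\|_q,\qquad t>0,
\label{LqLr}
\end{equation}
whose case $q=r=\infty$ is the maximum modulus theorem, and the dependence of
$C$ on $K$. For the heat equation, the maximum principle gives \eqref{LqLr} in
every open set with the constant of the whole space. No such principle is
available for \eqref{IVP}.

The problem of finding domain-independent estimates for the Stokes operator
goes back to Heywood and Xie. Xie \cite{X91} proved
$\|u\|_\infty^2\leq\frac1{2\pi}\|\nabla u\|_2\|\Delta u\|_2$ for the Dirichlet
Laplacian in every open subset of $\R^3$. In \cite{X92} he conjectured that
\begin{equation}
\|u\|_\infty^2\leq C\|\nabla u\|_2\|Au\|_2
\label{xie}
\end{equation}
holds with $C=1/(3\pi)$. Heywood \cite{He} explained the interest of
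\eqref{xie} with a constant independent of the domain: it frees the theory of
strong Navier-Stokes solutions from the regularity of the boundary. Brown and
Shen \cite{BSh} proved \eqref{xie} in bounded Lipschitz domains, with a
constant depending on the domain.

Much is known about \eqref{LqLr} when the constant may depend on $D$. For a
bounded smooth obstacle, the $L^q$-$L^r$ estimates are due to Borchers and
Sohr \cite{BS}, Iwashita \cite{I}, and Maremonti and Solonnikov \cite{MS}. The
case $q=r=\infty$ was settled for finite time by Abe and Giga \cite{AG}, see
also \cite{AGH}, and for all time by Maremonti \cite{Ma}, see also
\cite{BH}, \cite{A20}. For exterior Lipschitz domains, Tolksdorf and Watanabe
\cite{TW} treated a bounded range of exponents around $2$. Geng and Shen
\cite{GS} obtained the $L^\infty$ resolvent estimate for $n\geq3$ in bounded
$C^1$ domains and, for large spectral parameter, in exterior $C^1$ domains.
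Recently Shen \cite{Sh} reached bounded Lipschitz domains in $\R^3$. In these
works the constants depend on the local graph description of the boundary. The
works on large time in exterior domains also use that the obstacle is bounded.

We prove that convexity can replace all such assumptions. Theorem \ref{main}
gives \eqref{LqLr} with $C=C(n)$ for $1\leq q\leq r\leq\infty$, $r\geq2$. It
also gives
\begin{equation}
\|e^{-tA}P\dv F\|_\infty\leq Ct^{-1/2}\|F\|_\infty ,
\label{comp}
\end{equation}
where $P$ is the Helmholtz projection. For smooth exterior domains, Abe
\cite{A16} obtained a variant of \eqref{comp} with a stronger norm of $F$.
Theorem \ref{agmon} gives \eqref{xie} with an absolute constant. As far as we
know, the maximum modulus theorem is new even for one fixed obstacle, such as
an infinite cylinder or a polytope in dimension $n\geq4$. We do not obtain
Xie's value $1/(3\pi)$, and we make no assertion about \eqref{xie} for
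nonconvex obstacles.

After scaling to $t=1$, the proof splits into two parts. The first deals with
lengths below $1$. We test the equation with a solenoidal modification of
$|x|^{2-n}u$ that involves only integrals of $u$ along rays from the origin.
It vanishes on every obstacle which is star-shaped about the origin, and a
convex set is star-shaped about each of its points. The resulting quadratic
form is positive. Weighted positivity is a method of Maz'ya, see \cite{Mz}.
Our test function is the counterpart in physical space of a device from the
spectral analysis of the Stokes system in cones, due to Maz'ya and Plamenevskii
and to Kozlov, Maz'ya and Schwab, see \cite{KMS} and \cite[Chapter 5]{KMR}.
There the radial component of a homogeneous solution is rescaled to produce a
solenoidal test function.

The second part deals with lengths above $1$ and rests on duality and the
energy estimate. A resolvent solution with localized data looks like a
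potential flow at large scales. A compactness iteration of the type introduced
by Avellaneda and Lin \cite{AL} turns this into decay of its local energy. The
decay is faster where the boundary is nearly flat, and Steiner's formula shows
that a convex boundary is nearly flat at most places and scales. Together these
facts make the solution integrable modulo a gradient, and solenoidal data
annihilate the gradient.

Section \ref{result} contains the statements. The weighted inequality is
proved in Section \ref{whole}, and the consequences of convexity are collected
in Section \ref{geometry}. The two parts of the argument occupy Sections
\ref{regularity} and \ref{local}. They are combined in Section \ref{proof}.

\section{Results}
\label{result}

Throughout, $n\geq3$, $K\neq\R^n$ is a nonempty closed convex set,
$D=\R^n\setminus K$ and $d(x)=\operatorname{dist}(x,K)$. The set $D$ need not
be connected. We write $B(x,r)$ for open balls, $B_r=B(0,r)$ and
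$\Sp=\partial B_1$. Functions are complex-valued unless otherwise stated, and
functions on $D$ are extended by zero. We put
$\|\cdot\|_{q,S}=\|\cdot\|_{L^q(S)}$, $\|\cdot\|_q=\|\cdot\|_{q,\R^n}$ and
$\langle u,v\rangle=\int u\cdot v\,dx$, without conjugation. \emph{No constant
in this paper depends on $K$.}

Let $C^\infty_{0,\sigma}(D)$ be the space of smooth solenoidal fields with
compact support in $D$. Let $L^2_\sigma(D)$ and $V=V(D)$ be its closures in
$L^2$ and in $H^1$. Then
\begin{equation}
\langle f,\nabla\zeta\rangle=0\qquad
\bigl(f\in L^2_\sigma(D),\ \zeta\in H^1_{loc}(D),\ \nabla\zeta\in L^2(D)\bigr).
\label{orth}
\end{equation}
The Stokes operator $A$ is the nonnegative self-adjoint operator in
$L^2_\sigma(D)$ associated with the Dirichlet integral on $V$. Its domain is
denoted by $\mathcal D(A)$. Its resolvent and semigroup extend to $V^*$. For
$F\in L^2(D)^{n\times n}$, the symbol $P\dv F$ means the element
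$\varphi\mapsto-\langle F,\nabla\varphi\rangle$ of $V^*$. Weak solutions have a
pressure in $L^2_{loc}$ by de Rham's theorem.

We use the following result on the divergence equation, and its standard
version for an annulus.

\begin{proposition}[Bogovski\u\i, see {\cite[Section III.3]{Ga}}]
Let $U\subset B_5$ be an open set which is star-shaped with respect to every
point of a closed ball of radius $1/2$ contained in $U$. For every
$\varphi\in C_0^\infty(U)$ with integral zero there is $b\in C_0^\infty(U)^n$
such that $\dv b=\varphi$ and $\|\nabla b\|_s\leq C(n,s)\|\varphi\|_s$ for all
$s\in(1,\infty)$.
\label{bog}
\end{proposition}

Our main result reads as follows.

\begin{theorem}
Let $0\leq\vartheta<\pi/2$. There is a constant $C=C(n,\vartheta)$ such that
the following hold for every $K$ and every complex $t\neq0$ with
$|\arg t|\leq\vartheta$.
\begin{enumerate}
\item If $1\leq q\leq r\leq\infty$, $r\geq2$ and
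$f\in L^2_\sigma(D)\cap L^q(D)$, then
\begin{equation}
\|e^{-tA}f\|_r\leq C|t|^{-(n/q-n/r)/2}\|f\|_q .
\label{m1}
\end{equation}
\item If $2\leq q\leq r\leq\infty$ and $F\in L^2(D)\cap L^q(D)$, then
\begin{equation}
\|e^{-tA}P\dv F\|_r\leq C|t|^{-(n/q-n/r)/2-1/2}\|F\|_q .
\label{m2}
\end{equation}
\item If $1\leq q\leq r\leq2$ and $f\in L^2_\sigma(D)\cap L^q(D)$, then
\begin{equation}
\|\nabla e^{-tA}f\|_r\leq C|t|^{-(n/q-n/r)/2-1/2}\|f\|_q .
\label{m3}
\end{equation}
\end{enumerate}
\label{main}
\end{theorem}

Taking the Laplace transform along the ray $\arg t=-\frac12\arg\lambda$, we
deduce
\[
|\lambda|\,\|(\lambda+A)^{-1}f\|_q\leq C(n,\vartheta)\|f\|_q
\qquad(2\leq q\leq\infty,\ \lambda\neq0,\ |\arg\lambda|\leq2\vartheta)
\]
for $f\in L^2_\sigma(D)\cap L^q(D)$.

\begin{remark}
The restriction $r\leq2$ in \eqref{m3} is necessary. Let $L$ be a subspace of
codimension two, let $f\in C^\infty_{0,\sigma}(\R^n\setminus L)$, and let
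$A_\varepsilon$ be the Stokes operator outside the cylinder
$L+\overline{B_\varepsilon}$. The corresponding spaces $V$ increase to a dense
subspace of $V(\R^n\setminus L)$ as $\varepsilon\to0$. Hence
$e^{-A_\varepsilon}f$ converges in $H^1$ to the flow for $K=L$. This flow is
$e^\Delta f$, because $L$ has capacity zero and the pressure is square
integrable near $L$ by Lemma \ref{pressure}. A uniform bound for
$\|\nabla e^{-A_\varepsilon}f\|_r$ with $r>2$ would force $e^\Delta f$ to
vanish on $L$, which is false for suitable $f$.
\end{remark}

\begin{remark}
Some geometric hypothesis is needed in the $L^\infty$ theory. A layer is the
complement of two convex sets, and there the Stokes operator does not generate
an analytic semigroup on bounded solenoidal fields when $n\geq3$, see
\cite{vB}.
\end{remark}

The second theorem concerns the problem of Heywood and Xie.

\begin{theorem}
Let $n=3$. There is an absolute constant $C$ such that \eqref{xie} holds for
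every $K$ and every $u\in\mathcal D(A)$.
\label{agmon}
\end{theorem}

Finally, consider the Navier-Stokes system in the integral form
\begin{equation}
u(t)=e^{-tA}a-\int_0^te^{-(t-s)A}P\dv(u\otimes u)(s)\,ds .
\label{NS}
\end{equation}
The theorems of Leray \cite{L} and Kato \cite{Ka} for the whole space carry
over with uniform constants.

\begin{theorem}
There are constants $c,C>0$ depending only on $n$ such that the following hold
for every $K$ and every real $a\in L^2_\sigma(D)$.
\begin{enumerate}
\item If $0<\|a\|_\infty<\infty$, then \eqref{NS} has a solution
$u\in C([0,T];L^2_\sigma(D))$ with $T=c\|a\|_\infty^{-2}$ and
$\|u(t)\|_\infty\leq C\|a\|_\infty$.
\item If $\|a\|_n\leq c$, then \eqref{NS} has a bounded continuous solution
$u:(0,\infty)\to L^2_\sigma(D)$ with
$t^{1/4}\|u(t)\|_{2n}+t^{1/2}\|u(t)\|_\infty\leq C\|a\|_n$ for all $t>0$.
\end{enumerate}
\label{ns}
\end{theorem}

\section{Weighted inequality in the whole space}
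\label{whole}

From here through Section \ref{local}, $r$ denotes a radius. We use the
averages
\[
\Theta(h;x,r)=r^{-n/2}\|h\|_{2,B(x,r)},\qquad
N(u;x,r)=\Theta(u;x,r)+r\,\Theta(\nabla u;x,r).
\]
Write $x=r\omega$ with $\omega\in\Sp$. Given $\rho>0$ and a solenoidal field
$u\in H^1_{loc}(\R^n)$, set
\[
\varphi(r\omega)=\int_\rho^ru(s\omega)\cdot\omega\,ds\quad(r>\rho),\qquad
\varphi=0\quad\text{in }B_\rho,
\]
and define
\begin{equation}
T_\rho u=\max\{r,\rho\}^{2-n}u+(n-2)\,\varphi\,\frac{x}{r^n}.
\label{test}
\end{equation}
Since $\dv(x/r^n)=0$ and $\partial_r\varphi=u\cdot\omega$ for $r>\rho$, we have
$\dv T_\rho u=0$. The restriction of $T_\rho u$ to $B_R$ depends only on the
restriction of $u$ to $B_R$, and it does so continuously in $H^1(B_R)$. If $u$
vanishes on a convex set containing the origin, then so does $T_\rho u$.

\begin{lemma}
There is $c=c(n)>0$ such that
\begin{equation}
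\langle\nabla u,\nabla T_\rho u\rangle\geq c\,N(u;0,\rho)^2
\label{positive}
\end{equation}
for every $\rho>0$ and every real solenoidal $u\in H^1(\R^n)$ with compact
support.
\label{pos}
\end{lemma}

\begin{proof}
By scaling and mollification, we may take $\rho=1$ and $u$ smooth. Put
$w=\max\{r,1\}^{2-n}$. Integration in polar coordinates gives
\begin{equation}
\langle\nabla u,\nabla(wu)\rangle
=\int w|\nabla u|^2dx+\frac{n-2}2\int_\Sp|u|^2d\omega .
\label{first}
\end{equation}
Since $\dv u=0$, we have $x\cdot\Delta u=\Delta(x\cdot u)$. Therefore
\[
I:=\bigl\langle\nabla u,\nabla(\varphi\,x/r^n)\bigr\rangle
=-\int_{r>1}\Delta(x\cdot u)\,\varphi\,r^{-n}dx .
\]
Let $r=e^s$, $\varphi=e^s\psi(s,\omega)$ and $\partial=\partial_s$. Then
$x\cdot u=e^s(\partial+1)\psi$, and
\[
I=-\int_0^\infty\!\!\int_\Sp\psi\,
\bigl[(\partial+1)(\partial+n-1)+\Delta_\Sp\bigr](\partial+1)\psi\,d\omega\,ds .
\]
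Here
\[
(\partial+1)^2(\partial+n-1)=\partial^3+(n+1)\partial^2+(2n-1)\partial+(n-1).
\]
At $s=0$ we have $\psi=0$ and $\partial\psi=u\cdot\omega$. For large $s$ the
function $e^s\psi$ does not depend on $s$. When we integrate by parts, only
$\partial^3$ leaves a boundary term, and we obtain
\begin{equation}
I=\int_0^\infty\!\!\int_\Sp
\bigl\{(n+1)|\partial\psi|^2+|\nabla_\Sp\psi|^2-(n-1)\psi^2\bigr\}d\omega\,ds
-\frac12\int_\Sp(u\cdot\omega)^2d\omega .
\label{second}
\end{equation}
The flux of $u$ through each sphere is zero, so $\psi(s,\cdot)$ has mean zero.
The first nonzero eigenvalue of $-\Delta_\Sp$ is $n-1$. Thus the double
integral in \eqref{second} is nonnegative. Adding $(n-2)I$ to \eqref{first}, we
get
\[
\langle\nabla u,\nabla T_1u\rangle\geq\int_{B_1}|\nabla u|^2dx
+\frac{n-2}2\int_\Sp|u-(u\cdot\omega)\omega|^2d\omega .
\]
The last integral is positive for every nonzero constant vector. By the
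Poincar\'e and trace inequalities, the right-hand side is therefore at least
$c\|u\|^2_{H^1(B_1)}$.
\end{proof}

We also need upper bounds for the test function.

\begin{lemma}
Let $u\in H^1(\R^n)$ be solenoidal with support in $\overline{B_3}$, let
$0<\rho\leq1$, and put $M=\sup_{\rho\leq r\leq3}N(u;0,r)$. Then $v=T_\rho u$
satisfies
\begin{equation}
\|v\|_{H^1(\R^n\setminus\overline{B_1})}\leq CM,\qquad
\int_{B_2}|h||v|\,dx\leq CM\int_\rho^4r\,\Theta(h;0,r)\,dr
\label{upper}
\end{equation}
for every $h\in L^2(B_4)$, where $C=C(n)$.
\label{upp}
\end{lemma}

\begin{proof}
For $\rho\leq r\leq3$, Minkowski's inequality yields
\[
\|\varphi(r\,\cdot)\|_{H^1(\Sp)}\leq
C\int_\rho^r\bigl(\|u(s\,\cdot)\|_{2,\Sp}
+s\|(\nabla u)(s\,\cdot)\|_{2,\Sp}\bigr)ds\leq CrM .
\]
Indeed, by the Schwarz inequality the integral over $(\sigma/2,\sigma)$ is at
most $C\sigma N(u;0,\sigma)$, and we sum over $\sigma=2^{-k}r>\rho$. Moreover
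$\partial_r\varphi=u\cdot\omega$ for $r>\rho$, and this vanishes for $r>3$. The
first estimate in \eqref{upper} follows, and so do
\[
\|v\|_{2,B_\rho}\leq C\rho^{2-n/2}M,\qquad
\|v\|_{2,B_r\setminus B_{r/2}}\leq Cr^{2-n/2}M\quad(\rho\leq r\leq2).
\]
Hence $\int_{B_2}|h||v|\,dx\leq CM\sum r^2\Theta(h;0,r)$, where $r$ runs over
$\rho$ and the numbers $2^{1-k}\geq\rho$, $k\geq0$. It remains to note that
$r^2\Theta(h;0,r)\leq C\int_r^{2r}s\,\Theta(h;0,s)\,ds$.
\end{proof}

\section{Geometry of the obstacle and the pressure}
\label{geometry}

Let $x^*$ be the point of $K$ nearest to $x$. The map $x\mapsto x^*$ is
$1$-Lipschitz and $d$ is convex. In $D$ the field $\nu=\nabla d=(x-x^*)/d$ is
locally Lipschitz. For each $x\in D$,
\begin{equation}
\mathcal H_x:=\{y;\ (y-x)\cdot\nu(x)\geq0\}\subset D .
\label{half}
\end{equation}
We measure the bending of the boundary by the nonnegative measure
\[
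\mu(S)=\int_{S\cap D}\Delta d\,dx .
\]

\begin{lemma}
Let $y\in K$ and $0<s\leq r$. Then
\begin{equation}
\mu\bigl(B(y,r)\cap\{d<s\}\bigr)\leq Cr^{n-2}s .
\label{steiner}
\end{equation}
Moreover, a subset of $\partial K\cap\overline{B(y,r)}$ whose points have mutual
distances at least $s$ has at most $C(r/s)^{n-1}$ elements. Here $C=C(n)$.
\label{count}
\end{lemma}

\begin{proof}
Let $d'$ be the distance to $K'=K\cap\overline{B(y,r)}$. Since
$|x^*-y|\leq|x-y|$, we have $d=d'$ in $B(y,r)$. By Steiner's formula and the
monotonicity of intrinsic volumes \cite[Chapters 4 and 5]{Sc},
\[
|\{d'\leq s\}|=\sum_{k=0}^na_ks^k,\qquad a_0=|K'|,\quad 0\leq a_k\leq Cr^{n-k}.
\]
The surface $\{d'=s\}$ has area $\sum_{k\geq1}ka_ks^{k-1}$. Apply the
divergence theorem to $\nabla d'$ in $\{s'<d'<s\}$ and let $s'\to0$. This gives
\[
\int_{\{0<d'<s\}}\Delta d'\,dx=\sum_{k\geq2}ka_ks^{k-1}\leq Cr^{n-2}s,
\]
which proves \eqref{steiner}.

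The same formula with $2r$ in place of $r$ shows that
$B(y,2r)\cap\{0<d<s\}$ has volume at most $Cr^{n-1}s$. For each
$z\in\partial K\cap\overline{B(y,r)}$ this set contains half of $B(z,s/2)$,
because $K$ has a supporting hyperplane at $z$. The second assertion follows.
\end{proof}

A thin obstacle can cut a ball into pieces on which the pressure takes
unrelated values. We therefore subtract a separate constant on each piece.

\begin{lemma}
Let $B=B(z,r)$ and $B'=B(z,5r)$. Suppose that $p\in L^2_{loc}(D\cap B')$
satisfies $\nabla p=f+\dv F$ in $D\cap B'$, where $f,F\in L^2(D\cap B')$. Then
there is a locally constant function $[p]_B$ on $D\cap B$ such that
\begin{equation}
\|p-[p]_B\|_{2,S}\leq C|S|^{1/n}\|f\|_{2,D\cap B'}+C\|F\|_{2,D\cap B'}
\label{p-est}
\end{equation}
for every measurable $S\subset D\cap B$, where $C=C(n)$.
\label{pressure}
\end{lemma}

\begin{proof}
We may assume that $B=B_1$ and that $f$ and $F$ vanish outside $D\cap B_5$. Fix
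finitely many unit vectors $e_i$ such that every unit vector has inner product
greater than $1/2$ with one of them. Put $\beta_i=\overline{B(4e_i,1/2)}$, and
fix smooth functions $\chi_i$ with integral one supported in the interior of
$\beta_i$. Let $U_i$ be the set of those $x\in B_5$ for which the convex hull
of $\{x\}\cup\beta_i$ lies in $D$. This set is open. If it is nonempty, it
contains $\beta_i$ and is star-shaped with respect to every point of $\beta_i$.
In that case put $c_i=\int p\chi_i\,dx$.

Given $\varphi\in C_0^\infty(U_i)$, let $b$ be the solution of
$\dv b=\varphi-\chi_i\int\varphi$ from Proposition \ref{bog}. By the Sobolev
inequality,
\[
|\langle p-c_i,\varphi\rangle|=|\langle F,\nabla b\rangle-\langle f,b\rangle|
\leq C\|f\|_2\|\varphi\|_{2n/(n+2)}+C\|F\|_2\|\varphi\|_2 .
\]
Duality and H\"older's inequality yield
\begin{equation}
\|p-c_i\|_{2,S}\leq C|S|^{1/n}\|f\|_2+C\|F\|_2\qquad(S\subset U_i),
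\label{piece}
\end{equation}
first for relatively compact $S$ and then for all $S$.

Let $O$ be a component of $D\cap B_1$. It is covered by the open sets
$O_i=\{x\in O;\ \nu(x)\cdot e_i>1/2\}$. If $x\in O_i$, then
$\beta_i\subset\mathcal H_x$, so that $x\in\mathcal H_x\cap B_5\subset U_i$ by
\eqref{half}. If $x\in O_i\cap O_k$, this shows that $\beta_k\subset U_i$, and
\eqref{piece} gives
\[
|c_i-c_k|\leq C(\|f\|_2+\|F\|_2).
\]
Since $O$ is connected and the number of indices depends only on $n$, the same
bound holds whenever $O_i$ and $O_k$ are nonempty. Define $[p]_B$ on $O$ to be
one of these numbers. Summing \eqref{piece} over $i$, with $S\cap U_i$ in place
of $S$, we obtain \eqref{p-est}.
\end{proof}

\section{Regularity of the velocity}
\label{regularity}

The following estimate holds at every point and every scale, wherever the
obstacle lies.

\begin{proposition}
Let $u\in V$ and $h\in L^2(D)$ satisfy $-\Delta u+\nabla p=h$ in $D$. Then
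\begin{equation}
N(u;x,\rho)\leq CN(u;x,R)+C\int_\rho^Rr\,\Theta(h;x,r)\,dr
\label{potential}
\end{equation}
for all $x\in\R^n$ and $0<\rho\leq R$, where $C=C(n)$.
\label{pot}
\end{proposition}

\begin{proof}
We may assume that $u$ and $h$ are real. The estimate is trivial when $\rho/R$
is bounded below.

Suppose first that $x\in K$ or $B(x,R)\subset D$. After a translation and a
dilation, $x=0$, $R=20$ and $\rho\leq1$. Denote the right-hand side of
\eqref{potential}, with $C=1$, by $X$. A cut-off and the Bogovski\u\i\ operator
in $B_3\setminus\overline{B_2}$ provide a solenoidal field $\widetilde u$ with
\[
\widetilde u=u\ \text{ in }B_2,\qquad
\operatorname{supp}\widetilde u\subset\overline{B_3},\qquad
\|\widetilde u\|_{H^1}\leq C\|u\|_{H^1(B_3)}\leq CX .
\]
It need not vanish on $K\setminus B_2$. Put
$M=\sup_{\rho\leq r\leq3}N(\widetilde u;0,r)<\infty$. Fix $s\in[\rho,1]$, let
$v=T_s\widetilde u$, and take $\eta\in C_0^\infty(B_2)$ equal to one on $B_1$.

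We claim that $\eta v\in H^1_0(D\cap B_2)$. This is clear if
$B_{20}\subset D$, so let $0\in K$. We have $\eta v=\eta T_su$. If
$u\in C^\infty_{0,\sigma}(D)$, then $u$ vanishes on the convex set
$K+B_\varepsilon$ for some $\varepsilon>0$, and so does $T_su$. The claim for
$u\in V$ follows from the continuity of $T_s$ on $H^1(B_2)$.

Lemma \ref{pressure} gives $\|p-[p]_{B_2}\|_{2,D\cap B_2}\leq CX$. We may thus
test the equation with $\eta v$. Since $\dv v=0$, we find
\[
\langle\nabla\widetilde u,\nabla v\rangle
=\langle h,\eta v\rangle+\int_{D\cap B_2}(p-[p]_{B_2})\,v\cdot\nabla\eta\,dx
+\langle\nabla\widetilde u,\nabla((1-\eta)v)\rangle .
\]
By Lemma \ref{upp}, each term on the right is at most $CMX$. Lemma \ref{pos}
now gives $N(\widetilde u;0,s)^2\leq CMX$ for $\rho\leq s\leq1$. For
$1\leq s\leq3$ we have $N(\widetilde u;0,s)\leq CX$. Hence $M\leq CX$, which
proves \eqref{potential} in this case.

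Now let $0<d(x)<R$. If $d(x)\leq\rho\leq R/4$, we apply the first case at
$x^*$ with radii $2\rho$ and $R/2$. The inclusions
\[
B(x,\rho)\subset B(x^*,2\rho),\qquad B(x^*,r)\subset B(x,2r)\quad(r\geq d(x))
\]
then yield \eqref{potential}. So \eqref{potential} holds for all
$\rho\in[d(x),R]$. If $\rho<d(x)$, we apply the first case in $B(x,d(x))$, and
then the estimate just obtained with $d(x)$ in place of $\rho$.
\end{proof}

\begin{remark}
Let $K$ be bounded with nonempty interior, and let $u$ be the steady Stokes
flow past $K$ with velocity $u_\infty$ at infinity. The proof applies to $u$,
because $\eta v$ vanishes a.e.\ on $K$ and $\partial K$ is Lipschitz. Letting
$\rho\to0$ and $R\to\infty$, we get $\|u\|_\infty\leq C(n)|u_\infty|$.
\end{remark}

\begin{corollary}
For $u\in\mathcal D(A^{n+1})$ and $z\in\R^n$ we have
\begin{equation}
\|u\|_{\infty,B(z,1)}\leq C(n)\sum_{k=0}^n\|A^ku\|_{H^1(B(z,2))}.
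\label{bounded}
\end{equation}
\label{bdd}
\end{corollary}

\begin{proof}
Let $X$ be the sum on the right and let $x\in B(z,1)$. We claim that
$N(A^ku;x,r)\leq Cr^{-k}X$ for $0<r\leq1$ and $0\leq k\leq n$. This is trivial
for $k=n$. If it holds for $k+1$, then \eqref{potential} with $h=A^{k+1}u$
gives
\[
N(A^ku;x,\rho)\leq CX+CX\int_\rho^1r^{-k}dr\leq C\rho^{-k}X .
\]
The case $k=0$ gives $|u(x)|\leq CX$ at Lebesgue points.
\end{proof}

\section{Local energy decay of the resolvent}
\label{local}

Fix $\vartheta'\in(\pi/2,\pi)$. In this section
\begin{equation}
|\lambda|=1,\qquad|\arg\lambda|\leq\vartheta',
\label{lambda}
\end{equation}
and constants may depend on $n$ and $\vartheta'$. Note that
\begin{equation}
|\lambda a+b|\geq c(a+b)\qquad(a,b\geq0).
\label{coercive}
\end{equation}
For $g,G\in L^2(D)$, the Lax-Milgram theorem gives a unique
$w=\mathcal R(g,G)\in V$ with
\[
\lambda\langle w,\varphi\rangle+\langle\nabla w,\nabla\varphi\rangle
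=\langle g,\varphi\rangle+\langle G,\nabla\varphi\rangle\qquad(\varphi\in V).
\]
It satisfies the energy estimate
\begin{equation}
\|w\|_{H^1}\leq C(\|g\|_2+\|G\|_2).
\label{energy}
\end{equation}
If $u=\mathcal R(f,F)$, we have the duality relation
\begin{equation}
\langle g,u\rangle+\langle G,\nabla u\rangle
=\langle f,w\rangle+\langle F,\nabla w\rangle .
\label{dual}
\end{equation}
We call $u\in V$ \emph{free} in an open set $U$ if
$\lambda u-\Delta u+\nabla p=0$ in $D\cap U$ for some $p$. Its local energy is
\[
E(u;z,r)=\int_{B(z,r)}\bigl(|u|^2+|\nabla u|^2\bigr)dx .
\]

We first identify the large-scale limits of free solutions.

\begin{lemma}
Let $K_k$ be a sequence of obstacles, with associated $D_k$, $d_k$ and $\mu_k$.
Let $\lambda_k$ satisfy \eqref{lambda} and let $\varepsilon_k\downarrow0$.
Suppose that $u_k\in V(D_k)$ satisfies
\[
\lambda_ku_k-\varepsilon_k^2\Delta u_k+\nabla p_k=0\ \text{ in }D_k\cap B_1,
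\qquad
\int_{B_1}\bigl(|u_k|^2+\varepsilon_k^2|\nabla u_k|^2\bigr)dx=1 .
\]
Then, along a subsequence, the limit
\[
\mathcal E(\sigma)=\lim_{k\to\infty}
\int_{B_\sigma}\bigl(|u_k|^2+\varepsilon_k^2|\nabla u_k|^2\bigr)dx
\]
exists for all small $\sigma>0$, and $\mathcal E(\sigma)=o(\sigma^{n-2})$ as
$\sigma\to0$. If in addition $\mu_k(B_1)\to0$, then
$\mathcal E(\sigma)=O(\sigma^n)$.
\label{limit}
\end{lemma}

\begin{proof}
\emph{Step 1: convergence of the pressure.} Pass to a subsequence such that
$\lambda_k\to\lambda$ and $u_k\rightharpoonup u$ in $L^2(B_1)$. We may also
assume that $d_k$ converges locally uniformly to the distance function $d$ of a
closed convex set $K$. In this proof $K=\R^n$ is allowed, and so is
$K=\emptyset$ with $d=\infty$. A compact subset of $\R^n\setminus K$ lies in
$D_k$ for large $k$. By convexity, a compact subset of the interior of $K$ lies
in $K_k$ for large $k$. Hence $\dv u=0$ in $B_1$, and $u=0$ a.e.\ on
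$K\cap B_1$.

Put $\pi_k=p_k-[p_k]_{B_{1/5}}$ in $D_k\cap B_{1/5}$ and $\pi_k=0$ on $K_k$. By
Lemma \ref{pressure},
\begin{equation}
\|\pi_k\|_{2,S}\leq C|S|^{1/n}+C\varepsilon_k\qquad(S\subset B_{1/5}).
\label{equi}
\end{equation}
We may assume that $\pi_k\rightharpoonup\pi$ in $L^2(B_{1/5})$. On a ball
compactly contained in $B_{1/5}\setminus K$, the gradients
$\nabla\pi_k=-\lambda_ku_k+\varepsilon_k^2\Delta u_k$ converge strongly in
$H^{-1}$. So $\pi_k$ converges strongly in $L^2$ there, by Ne\v cas'
inequality. On compact subsets of the interior of $K$, the function $\pi_k$
eventually vanishes. Since $|\partial K|=0$, it follows from \eqref{equi} that
\begin{equation}
\pi_k\to\pi\ \text{ in }L^2(B_{1/5}),\qquad
\nabla\pi=-\lambda u\ \text{ in }B_{1/5}\setminus K .
\label{strong}
\end{equation}

\emph{Step 2: the boundary condition.} Let $B\subset B_{1/5}$ be a ball
centered at the origin, chosen disjoint from $K$ if $0\notin K$. We claim that
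\begin{equation}
\int_{B\setminus K}u\cdot\nabla\zeta\,dx=0\quad
\text{for all $\zeta\in H^1(B\setminus K)$ vanishing near $\partial B$}.
\label{noflux}
\end{equation}
This is clear whenever $\zeta$ extends to an element of $H^1_0(B)$. Such an
extension exists if $0\notin K$. It exists if $K$ has interior points, since
$\partial K$ is then locally Lipschitz. It also exists if $\dim K\leq n-2$,
since $K$ is then removable for $H^1$.

There remains the case $0\in K\subset\Pi=\{x_n=0\}$ with $\dim K=n-1$. Let
$x^0\in B$ be a relative interior point of $K$. Choose an $(n-1)$-simplex in $K$
having $x^0$ in its relative interior. Approximating its vertices, we obtain
simplices in $K_k$ which span hyperplanes $\Pi_k\to\Pi$. There is a ball
$B''\subset B$ about $x^0$ such that $\Pi_k\cap B''\subset K_k$ for large $k$.
Let $\chi\in C_0^\infty(B'')$. By \eqref{orth}, the integral of
$u_k\cdot\nabla\chi$ over either side of $\Pi_k$ is zero. Letting $k\to\infty$,
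we see that the normal trace of $u$ on $\Pi\cap B$ vanishes in the relative
interior of $K$.

By even reflection, write $\zeta=\zeta_1+1_{\{x_n>0\}}\zeta_2$, where
$\zeta_1,\zeta_2\in H^1$ have compact support in $B$ and the trace of $\zeta_2$
on $\Pi$ is supported in $K$. The part $\zeta_1$ contributes nothing to
\eqref{noflux}. By contraction toward a relative interior point of $K$, we
approximate $\zeta_2$ in $H^1_0(B)$ by functions whose traces have compact
support in the relative interior of $K$. Hence $\zeta_2$ contributes nothing
either, and \eqref{noflux} follows.

\emph{Step 3: convergence of the energy.} Let $0\leq\eta\in C_0^\infty(B)$.
Test the equation with $\eta\overline{u_k}$, and use \eqref{strong} and
\eqref{noflux} with $\zeta=\eta\overline\pi$. We get
\[
\begin{split}
\lambda_k\int\eta|u_k|^2+\varepsilon_k^2\int\eta|\nabla u_k|^2
&=\int\pi_k\,\overline{u_k}\cdot\nabla\eta+O(\varepsilon_k)\\
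&\to\int_{B\setminus K}\pi\,\overline u\cdot\nabla\eta=\lambda\int\eta|u|^2 .
\end{split}
\]
Thus $\lambda\int\eta|u_k-u|^2+\varepsilon_k^2\int\eta|\nabla u_k|^2\to0$. By
\eqref{coercive}, for small $\sigma$ we have
\[
\mathcal E(\sigma)=\int_{B_\sigma}|u|^2dx
=\int_{B_\sigma\setminus K}|\nabla\pi|^2dx .
\]

\emph{Step 4: decay.} By \eqref{strong} and \eqref{noflux}, $\pi$ is harmonic
in $B\setminus K$ and satisfies the weak Neumann condition. If $0$ is an
interior point of $K$, then $\mathcal E(\sigma)=0$ for small $\sigma$. If
$0\notin K$ or $\dim K\leq n-2$, then $\pi$ is harmonic in $B$ and
$\mathcal E(\sigma)=O(\sigma^n)$.

Suppose that $0\in\partial K$ and that $K$ has interior points. Flatten
$\partial K$ near $0$ by a bi-Lipschitz map and reflect $\pi$ evenly. The
result solves a scalar uniformly elliptic equation in divergence form, so it is
continuous by De Giorgi's theorem \cite[Theorem 8.22]{GT}. Caccioppoli's
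inequality gives $\mathcal E(\sigma)=o(\sigma^{n-2})$.

Suppose that $0\in K\subset\Pi$ with $\dim K=n-1$. Put
$Z=\overline{\Pi\setminus K}$ and
\[
\pi^\pm(x)=\pi(x',|x_n|)\pm\pi(x',-|x_n|).
\]
Taking even and odd $\zeta$ in \eqref{noflux}, we find that $\pi^+$ is harmonic
in $B$ and that $\pi^-$ is harmonic in $B\setminus Z$. Moreover,
$\pi^-\in H^1(B)$ has zero trace on $Z\cap B$. If $0\notin Z$, both functions
are smooth near $0$. If $0\in Z$, then by convexity $Z$ contains a half of
$\Pi$ having $0$ on its edge. Wiener's condition therefore holds at $0$, and
$\pi^-(x)\to0$ as $x\to0$, see \cite{GZ}. Caccioppoli's inequality again gives
$\mathcal E(\sigma)=o(\sigma^{n-2})$.

Finally, assume that $\mu_k(B_1)\to0$. Only the case $0\in\partial K$ needs
attention. The function $d$ is convex and harmonic in $B_1\setminus K$. Hence it
coincides with a nonconstant affine function $\ell$ on each component $O$ of
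this set. Since $\ell>0$ in $O$ and $\ell=0$ on $B_1\cap\partial O$, we have
$O=B_1\cap\{\ell>0\}$. Only finitely many of these disjoint caps meet
$B_{1/2}$, and those whose closure contains $0$ are half-balls. On a half-ball,
$\pi$ extends harmonically by even reflection near $0$. So $\nabla\pi$ is
bounded near $0$, and $\mathcal E(\sigma)=O(\sigma^n)$.
\end{proof}

\begin{proposition}
Let $z\in\R^n$, let $1\leq r\leq R$, and let $u$ be free in $B(z,R)$.
\begin{enumerate}
\item There are $\alpha\in(0,1]$ and $C$, depending only on $n$ and
$\vartheta'$, such that
\begin{equation}
E(u;z,r)\leq C(r/R)^{n-2+\alpha}E(u;z,R).
\label{decay1}
\end{equation}
\item There are $\delta>0$ and $C$, depending only on $n$ and $\vartheta'$,
such that
\begin{equation}
E(u;z,r)\leq C(r/R)^{n-\alpha/2}E(u;z,R)
\label{decay2}
\end{equation}
provided that $\mu(B(z,s))\leq\delta s^{n-1}$ for all $s\in[r,R]$.
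\end{enumerate}
\label{LED}
\end{proposition}

\begin{proof}
Write $E(s)=E(u;z,s)$. There is an integer $k_0\geq2$, depending only on $n$
and $\vartheta'$, such that whenever $R\geq k_0$ we have
\begin{equation}
E(\sigma R)\leq\tfrac12\sigma^{n-2}E(R)\quad
\text{for some }\sigma\in[1/k_0,1/2].
\label{step}
\end{equation}
Otherwise there is a counterexample for each $k_0=k$. Rescale its ball
$B(z,R)$ to $B_1$ and normalize the energy. A subsequence then satisfies the
assumptions of Lemma \ref{limit} with $\varepsilon_k=1/R$, and it has
$\mathcal E(\sigma)\geq\frac12\sigma^{n-2}$ for all small $\sigma$. This
contradicts that lemma.

Define $\alpha$ by $k_0^{-\alpha}=1/2$. The factor in \eqref{step} is then at
most $\sigma^{n-2+\alpha}$. Starting from $R$, we apply \eqref{step} repeatedly,
and we stop at the last radius $R'$ which is at least $\max\{r,k_0\}$. Then
$r\leq R'\leq k_0^2r$ and $E(R')\leq(R'/R)^{n-2+\alpha}E(R)$. This proves
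\eqref{decay1}, the case $R<k_0$ being trivial.

In the same way, the last assertion of Lemma \ref{limit} gives an integer $k_1$
with the following property. If $R\geq k_1$ and $\mu(B(z,R))\leq R^{n-1}/k_1$,
then $E(\sigma R)\leq\sigma^{n-\alpha/2}E(R)$ for some
$\sigma\in[1/k_1,1/2]$. Iteration gives \eqref{decay2} with $\delta=1/k_1$.
\end{proof}

We now sum the local energies. For $j\in n^{-1/2}\mathbb Z^n$, let $Q_j$ be the
cube with center $j$ and side $n^{-1/2}$. These cubes tile $\R^n$ and have
diameter one. Set
\[
\am h_q=\bigl\|\,(\|h\|_{2,Q_j})_j\,\bigr\|_{\ell^q}\qquad(1\leq q\leq\infty).
\]
Then $\am h_2=\|h\|_2$, and $\am h_q\leq\|h\|_q$ for $q\geq2$.

\begin{proposition}
Let $w=\mathcal R(g,G)$ and $m=|\nabla w|+(1+d)^{-1}|w|$. Then
\begin{equation}
\am m_q\leq C\bigl(\am g_q+\am G_q\bigr)\qquad(1\leq q\leq2).
\label{sum}
\end{equation}
\label{summable}
\end{proposition}

\begin{proof}
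The case $q=2$ is \eqref{energy}. By interpolation for the linear map
$(g,G)\mapsto(\nabla w,(1+d)^{-1}w)$, it suffices to treat $q=1$. By
superposition and translation, we may assume that $g$ and $G$ are supported in
$Q_0$ and that $\|g\|_2+\|G\|_2=1$. Then $w$ is free outside $\overline{B_1}$.

\emph{Step 1: the energy far from the source.} For $R\geq1$ let $e(R)$ be the
$H^1$ norm of $w$ over $\{|x|>R\}$. Let $(f,F)$ be
$(\overline w,\nabla\overline w)$ on this set and zero elsewhere. Then
$u=\mathcal R(f,F)$ is free in $B_R$. By \eqref{dual}, \eqref{decay1} and
\eqref{energy},
\[
e(R)^2=\langle g,u\rangle+\langle G,\nabla u\rangle
\leq E(u;0,1)^{1/2}\leq CR^{-(n-2+\alpha)/2}e(R).
\]
Hence
\begin{equation}
e(R)\leq CR^{-(n-2+\alpha)/2}.
\label{tail}
\end{equation}

\emph{Step 2: a gain away from the obstacle.} Suppose that $w$ is free in a
ball $B(y,r)\subset D$. The antisymmetric part $\Omega$ of $\nabla w$ solves
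$\lambda\Omega=\Delta\Omega$ there. Caccioppoli's inequality and
\eqref{coercive} give
$\|\Omega\|_{2,B(y,r/2)}\leq Cr^{-1}\|\Omega\|_{2,B(y,r)}$. Since $\dv w=0$, it
follows that
\[
\|\nabla w\|_{2,B(y,r/4)}\leq
C\|\Omega\|_{2,B(y,r/2)}+Cr^{-1}\|w\|_{2,B(y,r/2)}\leq Cr^{-1}E(w;y,r)^{1/2}.
\]
Let $S\subset\{d\geq\tau/2\}$, and suppose that $w$ is free in the
$\tau/2$-neighborhood $S'$ of $S$. A covering argument now gives
\begin{equation}
\|m\|_{2,S}\leq C\tau^{-1}\|w\|_{H^1(S')}.
\label{gain}
\end{equation}

\emph{Step 3: decomposition into layers.} From now on $R$, $\tau$ and $\rho$
are powers of $2$, with $R\geq2^{10}$ and $\tau\geq1$. Let $J(R,\tau)$ be the
set of indices $j$ such that
\[
R\leq|j|<2R,\qquad\tau\leq1+d(j)<2\tau,\qquad Q_j\cap D\neq\emptyset,
\]
and put $I(R,\tau)=\sum_{j\in J(R,\tau)}\|m\|_{2,Q_j}$. If $\tau\geq8$, then
$d\geq\tau/2$ on these cubes. So \eqref{gain}, with $R/64$ in place of $\tau$,
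and the Schwarz inequality give
\begin{equation}
\sum_{\tau\geq R/64}I(R,\tau)\leq CR^{n/2-1}e(R/2).
\label{far}
\end{equation}

Let $\tau\leq R/128$. Choose a maximal subset $Y$ of
$\partial K\cap\{3R/4\leq|x|\leq3R\}$ whose points have mutual distances at
least $\tau$. Each $Q_j$ with $j\in J(R,\tau)$ lies in $B(y,4\tau)$ for some
$y\in Y$, and such a ball contains at most $C\tau^n$ cubes. Hence
\begin{equation}
I(R,\tau)\leq C\tau^{n/2-1}\sum_{y\in Y}E(w;y,8\tau)^{1/2}.
\label{layer}
\end{equation}
Here \eqref{gain} is used if $\tau\geq8$, and the Schwarz inequality alone
suffices if $\tau<8$.

\emph{Step 4: counting the nonflat balls.} For $y\in Y$, let $\rho(y)$ be the
smallest $\rho\in[8\tau,R/8]$ such that
\begin{equation}
\mu(B(y,\rho))>\delta(\rho/2)^{n-1}.
\label{bad}
\end{equation}
If there is none, let $\rho(y)=R/4$. Then $\mu(B(y,s))\leq\delta s^{n-1}$ for
all real $s$ with $8\tau\leq s\leq\rho(y)/2$. We use \eqref{decay2} on this
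range, if it is nonempty, and \eqref{decay1} between $\rho(y)$ and $R/4$. Since
$B(y,R/4)\subset\{|x|>R/2\}$, we obtain
\begin{equation}
E(w;y,8\tau)\leq C\Bigl(\frac\tau\rho\Bigr)^{n-\alpha/2}
\Bigl(\frac\rho R\Bigr)^{n-2}e(R/2)^2,\qquad\rho=\rho(y).
\label{each}
\end{equation}

We claim that $Y_\rho=\{y\in Y;\ \rho(y)=\rho\}$ satisfies
\begin{equation}
\#Y_\rho\leq C(R/\rho)^{n-2}(\rho/\tau)^{n-1}.
\label{number}
\end{equation}
For $\rho=R/4$ this follows from the second assertion of Lemma \ref{count}. For
$\rho\leq R/8$, take a maximal disjoint family of balls $B(y,\rho)$ with
$y\in Y_\rho$. They lie in $\{d<\rho\}$ and in one ball of radius $7R$ centered
on $K$. By \eqref{steiner} and \eqref{bad}, their number is at most
$C(R/\rho)^{n-2}$. The doubled balls cover $Y_\rho$, and by Lemma \ref{count}
each of them contains at most $C(\rho/\tau)^{n-1}$ points of $Y$. This proves
\eqref{number}.

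Inserting \eqref{each} and \eqref{number} into \eqref{layer}, we arrive at
\[
I(R,\tau)\leq CR^{n/2-1}e(R/2)\sum_{8\tau\leq\rho\leq R/4}
\Bigl(\frac\rho\tau\Bigr)^{\alpha/4}
\leq CR^{n/2-1}\Bigl(\frac R\tau\Bigr)^{\alpha/4}e(R/2).
\]
Together with \eqref{far} and \eqref{tail}, this gives
$\sum_\tau I(R,\tau)\leq CR^{-\alpha/4}$, which is summable over $R$. The cubes
with $|j|<2^{10}$ are controlled by \eqref{energy}. Thus $\am m_1\leq C$.
\end{proof}

Proposition \ref{summable} does not bound $w$ itself far from the obstacle. The
missing part is a gradient, and this is enough for solenoidal data.

\begin{proposition}
Let $f\in L^2_\sigma(D)$, $F\in L^2(D)$ and $u=\mathcal R(f,F)$. Then
\begin{equation}
\am u_q+\am{\nabla u}_q\leq C\bigl(\am f_q+\am F_q\bigr)
\qquad(2\leq q\leq\infty),
\label{amalgam}
\end{equation}
where $C=C(n,\vartheta')$.
\label{res}
\end{proposition}

\begin{proof}
Let $g,G\in L^2(D)$ have bounded support. Let $w$ and $m$ be as in Proposition
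\ref{summable}, and let $p$ be the pressure of $w$, so that
\[
\nabla p=g-\lambda w+\dv(\nabla w-G)\quad\text{in }D.
\]
Fix a partition of unity $\{\psi_j\}$ consisting of translates of one function,
with $\psi_j\in C_0^\infty(B(j,1))$. Fix also $\phi\in C_0^\infty(B_1)$ with
integral one. On $D\cap B(j,1)$ set
\[
p_j=[p]_{B(j,1)}\ \text{ if }d(j)\leq10,\qquad
p_j=\phi*p\ \text{ if }d(j)>10 .
\]
Define $\widetilde p=\sum_j\psi_jp_j\in C^\infty(D)$, and put
$W=\lambda w+\nabla\widetilde p$ in $D$. We claim that
\begin{equation}
\|W\|_{2,Q_k}\leq C\bigl\|\,|g|+|G|+m\,\bigr\|_{2,B(k,12)}
\label{W}
\end{equation}
for every lattice point $k$.

If $d(k)>12$, then $\widetilde p=\phi*p$ on $Q_k$, and there
\[
W=\lambda(w-\phi*w)+\phi*g+\dv\bigl(\phi*(\nabla w-G)\bigr).
\]
So \eqref{W} follows from the Poincar\'e inequality. If $d(k)\leq12$, we write
\[
\nabla\widetilde p=\sum_j\bigl\{\psi_j\nabla p_j+(p_j-p)\nabla\psi_j\bigr\}.
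\]
We estimate the terms by Lemma \ref{pressure}, applied in $B(j,1)$ if
$d(j)\leq10$ and in $B(j,2)$ if $d(j)>10$. Since $|w|\leq25m$ in $B(k,12)$, we
obtain \eqref{W} again.

Let $1/q+1/q'=1$. By \eqref{W} and \eqref{sum}, we have
$\nabla\widetilde p\in L^2(D)$ and
\[
\am W_{q'}+\am{\nabla w}_{q'}\leq C\bigl(\am g_{q'}+\am G_{q'}\bigr).
\]
From \eqref{dual} and \eqref{orth} we get
\[
\langle g,u\rangle+\langle G,\nabla u\rangle
=\lambda^{-1}\langle f,W\rangle+\langle F,\nabla w\rangle .
\]
Taking the supremum over $g$ and $G$ gives \eqref{amalgam}.
\end{proof}

\section{Proof of the main theorems}
\label{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The class of obstacles is invariant under dilations, so we may assume that
$|t|=1$. Put $\vartheta'=3\pi/4+\vartheta/2$, and let $\Gamma$ be the boundary
of $\{|\lambda|>1,\ |\arg\lambda|<\vartheta'\}$, oriented upward. On $\Gamma$
we have $|e^{\lambda t}|\leq Ce^{-c|\lambda|}$.

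Let $2\leq q\leq r\leq\infty$. Let $f\in L^2_\sigma(D)\cap L^q(D)$ and
$F\in L^2(D)\cap L^q(D)$, and set
\[
u_\lambda=(\lambda+A)^{-1}(f+P\dv F),\qquad u=e^{-tA}(f+P\dv F).
\]
For $\kappa\geq1$, dilation by $\kappa$ or by $1/\kappa$ has norm at most
$C\kappa^n$ with respect to $\am\cdot_q$. We apply Proposition \ref{res} to the
obstacle $\kappa K$ with $\kappa=|\lambda|^{1/2}$, and obtain
\[
\am{u_\lambda}_q+\am{\nabla u_\lambda}_q\leq
C|\lambda|^{n+1}\bigl(\|f\|_q+\|F\|_q\bigr)\qquad(\lambda\in\Gamma).
\]
The formula
\[
A^ku=\frac1{2\pi i}\int_\Gamma(-\lambda)^ke^{\lambda t}u_\lambda\,d\lambda
\]
holds in $V$. It gives
\[
\am{A^ku}_q+\am{\nabla A^ku}_q\leq C\bigl(\|f\|_q+\|F\|_q\bigr)
\qquad(0\leq k\leq n).
\]
Since $|Q_j|\leq1$ and $q\leq r$, Corollary \ref{bdd} now yields
\[
\|u\|_r\leq\bigl\|\,(\|u\|_{\infty,Q_j})_j\,\bigr\|_{\ell^q}
\leq C\bigl(\|f\|_q+\|F\|_q\bigr).
\]
This proves \eqref{m2}, and \eqref{m1} for $q\geq2$.

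The semigroup is symmetric with respect to $\langle\cdot,\cdot\rangle$. For
$1\leq q\leq2$, the case $(2,q')$ of \eqref{m1} therefore implies the case
$(q,2)$. Writing $e^{-tA}=e^{-tA/2}e^{-tA/2}$, we obtain \eqref{m1} for
$q\leq2\leq r$. Finally, let $1\leq q\leq r\leq2$. Then \eqref{m3} follows from
\[
\langle\nabla e^{-tA}f,F\rangle=-\langle f,e^{-tA}P\dv F\rangle
\qquad\bigl(F\in L^2(D)\cap L^{r'}(D)\bigr)
\]
and the case $(r',q')$ of \eqref{m2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{agmon}]
For $n=3$, the H\"older and Sobolev inequalities give
$N(u;x,R)\leq CR^{-1/2}\|\nabla u\|_2$. Also
$\Theta(Au;x,s)\leq s^{-3/2}\|Au\|_2$. Letting $\rho\to0$ in
\eqref{potential}, we find
\[
\|u\|_\infty\leq CR^{-1/2}\|\nabla u\|_2+CR^{1/2}\|Au\|_2
\]
for every $R>0$. Minimizing over $R$ gives \eqref{xie}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ns}]
Let $\Phi(u)$ be the right-hand side of \eqref{NS}, and let $C_0$ be the
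constant of Theorem \ref{main} for $\vartheta=0$. We use the metric
$\sup_t\|u(t)-v(t)\|_2$. By Fatou's lemma, the two sets considered below are
complete for it. From \eqref{m2} with $q=r=2$,
\begin{equation}
\|\Phi(u)(t)-\Phi(v)(t)\|_2\leq
C_0\int_0^t(t-s)^{-1/2}\bigl(\|u\|_\infty+\|v\|_\infty\bigr)\|u-v\|_2\,ds .
\label{contract}
\end{equation}

For the first assertion, consider the functions $u\in C([0,T];L^2_\sigma(D))$
with $\|u(t)\|_\infty\leq M:=2C_0\|a\|_\infty$. By \eqref{m1} and \eqref{m2}
with $q=r=\infty$,
\[
\|\Phi(u)(t)\|_\infty\leq M/2+2C_0T^{1/2}M^2 .
\]
If $8C_0T^{1/2}M=1$, this and \eqref{contract} show that $\Phi$ is a
contraction of this set into itself.

For the second assertion, consider the bounded continuous functions
$u:(0,\infty)\to L^2_\sigma(D)$ with
\[
t^{1/4}\|u(t)\|_{2n}+t^{1/2}\|u(t)\|_\infty\leq M:=4C_0\|a\|_n .
\]
By \eqref{m2} with $(q,r)=(n,2n)$ and $(q,r)=(2n,\infty)$, the norms in
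$L^{2n}$ and in $L^\infty$ of the integral in \eqref{NS} are at most
\[
C_0M^2\int_0^t(t-s)^{-3/4}s^{-1/2}ds\quad\text{and}\quad
C_0M^2\int_0^t(t-s)^{-3/4}s^{-3/4}ds ,
\]
respectively. These are constant multiples of $M^2t^{-1/4}$ and $M^2t^{-1/2}$.
By \eqref{contract}, the Lipschitz constant of $\Phi$ is at most $2\pi C_0M$.
Hence $\Phi$ is a contraction of this set into itself once $\|a\|_n\leq c(n)$.
\end{proof}

\end{document}
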